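\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mod}{mod}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\pom}{\partial\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{problem}[equation]{Problem}
\numberwithin{equation}{section}

\title[Connectivity and the Riemann mapping problem]{Connectivity conditions and the quasiconformal Riemann mapping problem in space}
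\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Motivated by work of Tapiola and Tolsa on chord-arc domains, we solve the quasiconformal Riemann mapping problem for bounded domains in $\R^3$ with Ahlfors--David regular boundary. Such a domain is a quasiconformal image of the ball if and only if its complement is linearly locally connected and it satisfies an analogue of the Harnack chain condition for loops. Only the upper bound on the area of the boundary is needed. We also show that, in $\R^{n+1}$ with $n\ge2$ and $n\ne3$, the same condition on loops decides whether a quasisymmetric or bi-Lipschitz embedding of $\Sp^n$ extends to a quasiconformal or bi-Lipschitz homeomorphism of the whole space. The proofs combine Gromov hyperbolicity, uniformization of metric spheres and controlled topology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

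In the plane, connectivity conditions produce parametrizations. A bounded simply connected domain is a conformal image of the disc, and a Jordan curve of bounded turning is the image of a circle under a quasiconformal map of the plane \cite{Ah}. The \emph{quasiconformal Riemann mapping problem} asks for a geometric description of the domains in $\R^3$ that are quasiconformal images of the ball. Gehring and V\"ais\"al\"a \cite{GV} showed in 1965 that topology does not decide this: the complement must be linearly locally connected, which rules out inward spires and outward ridges. The sufficient conditions known to us either start from a map defined near the boundary \cite{Ge} or concern special shapes, such as the cylinders characterized by V\"ais\"al\"a \cite{V3}.

We study this problem for domains with Ahlfors--David regular (ADR) boundary. Our starting point is the following theorem, which turns connectivity of a domain into structure on its boundary. The terminology is explained in Section \ref{s:not}.

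\begin{theorem}[Tapiola and Tolsa \cite{TT}]\label{t:TT}
The boundary of a $2$-sided chord-arc domain in $\R^{n+1}$ supports a weak $1$-Poincar\'e inequality and is a Loewner space.
\end{theorem}

By Bonk and Kleiner \cite{BK}, such a boundary in $\R^3$ has a quasisymmetric parametrization as soon as it is a topological sphere. This does not parametrize the domain (see Example \ref{e:wild}). We show that the missing ingredient is one more connectivity condition. The Harnack chain condition asks that two points can be joined by a path that keeps away from the boundary. The \emph{Harnack disc condition} (see Definition \ref{d:disc}) asks that a loop can be spanned by a disc that keeps away from the boundary. Our main result assumes neither corkscrews nor Harnack chains.

\begin{theorem}\label{t:main}
Let $\Omega\subset\R^3$ be a bounded domain such that
\begin{equation}\label{e:area}
\Hc^2(\pom\cap B(x,r))\le Dr^2\qquad\text{for all }x\in\R^3,\ r>0.
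\end{equation}
The following are equivalent:
\begin{enumerate}
\item[(a)] there is a quasiconformal homeomorphism from the unit ball onto $\Omega$;
\item[(b)] $\Omega$ satisfies the Harnack disc condition and $\R^3\setminus\Omega$ is linearly locally connected (see Definition \ref{d:llc});
\item[(c)] $\Omega$ satisfies the Harnack disc condition, $\R^3\setminus\Omega$ is connected, and the quasihyperbolic metric of $\Omega$ is Gromov hyperbolic.
\end{enumerate}
The constants in each condition depend only on $D$ and the constants in any other.
\end{theorem}

The theorem is false without \eqref{e:area} (see Example \ref{e:snow}). The map in (a) comes from the next result, which needs no assumption on the boundary.

\begin{theorem}\label{t:rigid}
Let $n\ge2$, $n\ne3$, and let $\Omega\subsetneq\R^{n+1}$ be a domain whose quasihyperbolic metric $k$ is uniformly contractible. Then every quasi-isometry $g\colon\Hy^{n+1}\to(\Omega,k)$ is at bounded distance from a bi-Lipschitz homeomorphism, quantitatively. This homeomorphism is quasiconformal.
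\end{theorem}

Theorem \ref{t:rigid} also gives a Schoenflies theorem. It is a metric counterpart of Bing's theorem that a sphere in $\R^3$ is tame when its complement is uniformly locally simply connected \cite{Bi2}.

\begin{theorem}\label{t:sch}
Let $n\ge2$, $n\ne3$. A quasisymmetric embedding $\varphi\colon\Sp^n\to\R^{n+1}$ extends to a quasiconformal homeomorphism of $\R^{n+1}$ if and only if both components of $\R^{n+1}\setminus\varphi(\Sp^n)$ satisfy the Harnack disc condition. The same condition characterizes the bi-Lipschitz embeddings that extend to bi-Lipschitz homeomorphisms of $\R^{n+1}$.
\end{theorem}

For chord-arc domains we obtain the following.

\begin{corollary}\label{c:cad}
Let $\Omega\subset\R^3$ be a bounded chord-arc domain with connected complement.
\begin{enumerate}
\item[(a)] $\Omega$ is a quasiconformal image of the ball if and only if it satisfies the Harnack disc condition. In that case $\pom$ is quasisymmetric to $\Sp^2$ and supports a weak $1$-Poincar\'e inequality.
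\item[(b)] $\Omega$ is the image of the ball under a quasiconformal homeomorphism of $\R^3$ if and only if both $\Omega$ and $\R^3\setminus\overline\Omega$ satisfy the Harnack disc condition.
\end{enumerate}
\end{corollary}

Part (a) gives a boundary Poincar\'e inequality from connectivity on one side only. Harnack chains on one side do not suffice for this, even if the boundary is connected \cite[Section 8]{TT}.

The proof of Theorem \ref{t:main} follows the scheme familiar from work on Cannon's conjecture \cite{Can,BK}: one shows that a boundary at infinity is a sphere, and then bounds a discrete modulus on it. The main new points are that linear local connectivity of the complement forces hyperbolicity, and that the Euclidean area of $\pom$ controls the modulus. The latter holds although the boundary at infinity may be very different from $\pom$.

Several ideas are borrowed. The Harnack disc condition is a variant of the higher order uniformity conditions of Alestalo \cite{Al} and of Heinonen and Yang \cite{HY}. The passage from small fillings to thin triangles is due to Gromov \cite{Gr} (see also \cite{Ol}). The recognition of the sphere adapts an argument of Bestvina and Mess \cite{BM} for groups. The gluing of local maps in Theorem \ref{t:rigid} follows Carleson \cite{Car} and Tukia and V\"ais\"al\"a \cite{TV1,TV2}. Related classification results for high-dimensional manifolds of bounded geometry were obtained by Attie \cite{At} by means of surgery.

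Section \ref{s:not} contains the definitions and the results that we quote. Section \ref{s:hyp} derives uniform contractibility and hyperbolicity from the connectivity conditions. Sections \ref{s:sphere} and \ref{s:mod} show that the boundary at infinity is quasisymmetric to $\Sp^2$. We prove Theorem \ref{t:rigid} in Section \ref{s:rigid} and the other results in Section \ref{s:proofs}. Section \ref{s:ex} has examples and two problems.

\section{Notation, basic definitions and auxiliary results}\label{s:not}

We use the following conventions.
\begin{itemize}
\item $\Omega\subsetneq\R^{n+1}$ is a domain, $n\ge2$, $E=\R^{n+1}\setminus\Omega$ and $\delta(X)=\dist(X,\pom)$. We identify $\Sp^{n+1}$ with $\R^{n+1}\cup\{\infty\}$.
\item $B(X,r)$ is an open ball, and $\ell(\gamma)$ is the Euclidean length of a path $\gamma$.
\item We write $a\lesssim b$ if $a\le Cb$, where $C$ depends only on $n$ and the constants in the current hypotheses. The words ``bounded'' and ``quantitatively'' refer to the same dependence.
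\item An embedding $f$ is \emph{quasisymmetric} if $d(x,a)\le t\,d(x,b)$ implies $d(fx,fa)\le\eta(t)\,d(fx,fb)$, for some homeomorphism $\eta$ of $[0,\infty)$.
\item A \emph{quasi-isometry} distorts distances by bounded multiplicative and additive constants, and every point of its target is at bounded distance from its image.
\end{itemize}

\subsection{Connectivity conditions}
The boundary $\pom$ is \emph{ADR} if $\Hc^n(\pom\cap B(x,r))\approx r^n$ for $x\in\pom$ and $0<r<\diam\pom$. A \emph{chord-arc domain} has ADR boundary, interior and exterior corkscrews, and Harnack chains. It is \emph{$2$-sided} if its exterior is also a chord-arc domain. We refer to \cite{TT} for these standard notions and for Poincar\'e inequalities. Chord-arc domains are uniform domains; see \cite{AHMNT}.

\begin{defin}\label{d:disc}
An open set $\Omega$ satisfies the \emph{Harnack disc condition} if for every $\Lambda\ge1$ there is $C(\Lambda)$ with the following property. If $\rho>0$ and $\gamma$ is a loop in $\Omega$ with $\dist(\gamma,\pom)\ge\rho$ and $\diam\gamma\le\Lambda\rho$, then $\gamma$ is null-homotopic in a set $S\subset\Omega$ with
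\[
\dist(S,\pom)\ge\rho/C(\Lambda)\qquad\text{and}\qquad\diam S\le C(\Lambda)\rho .
\]
\end{defin}

A domain with this property is simply connected.

\begin{defin}\label{d:llc}
A metric space $Z$ is \emph{linearly locally connected} ($\lambda$-LLC, $\lambda\ge1$) if, for every ball $B(x,r)$,
\begin{enumerate}
\item[(i)] any two points of $Z\cap B(x,r)$ lie in a continuum in $Z\cap B(x,\lambda r)$;
\item[(ii)] any two points of $Z\setminus B(x,r)$ lie in a continuum in $Z\setminus B(x,r/\lambda)$.
\end{enumerate}
For $Z=E$ we allow all centres $x\in\R^{n+1}$.
\end{defin}

\subsection{The quasihyperbolic metric}
The quasihyperbolic length of a path is $\ell_k(\gamma)=\int_\gamma ds/\delta$. It defines a proper geodesic metric $k$ on $\Omega$, with balls $B_k(X,R)$ and geodesics $[X,Y]$. For the upper half-space this is the hyperbolic space $\Hy^{n+1}$. We often use the elementary bounds
\[
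k(X,Y)\ge\log\Big(1+\frac{|X-Y|}{\min\{\delta(X),\delta(Y)\}}\Big),\qquad
k(X,Y)\le\frac{2|X-Y|}{\delta(X)}\quad\text{if }|X-Y|\le\frac{\delta(X)}2 .
\]
They show that a connected set $S\subset\Omega$ has bounded $k$-diameter exactly when $\diam S\lesssim\dist(S,\pom)$. So the Harnack disc condition says that for each $R$ there is $R'$ such that loops in $B_k(X,R)$ are null-homotopic in $B_k(X,R')$, for all $X$.

We call $(\Omega,k)$ \emph{uniformly contractible} if for each $R$ there is $R'$ such that all inclusions $B_k(X,R)\to B_k(X,R')$ are null-homotopic. We call it \emph{uniformly acyclic} if, instead, these inclusions vanish on reduced integral homology.

Quasiconformal maps between proper subdomains of $\R^{n+1}$ are quasi-isometries for $k$, quantitatively \cite{GO}. Hence they preserve the Harnack disc condition. Conversely, a homeomorphism that is bi-Lipschitz for $k$ is quasiconformal, since $k$ is conformal to the Euclidean metric.

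\subsection{Gromov hyperbolicity}
A geodesic space is \emph{Gromov hyperbolic} if each side of each geodesic triangle lies within a fixed distance of the other two sides. We use the basic theory from \cite[Chapter III.H]{BH}.

Suppose that $(\Omega,k)$ is hyperbolic, and fix $O\in\Omega$. The Gromov product is $(X|Y)=\frac12(k(O,X)+k(O,Y)-k(X,Y))$. We denote the boundary at infinity by $Z$. The space $\Omega\cup Z$ is compact and metrizable, and $Z$ has a visual metric $d(\xi,\zeta)\approx e^{-\eps_0(\xi|\zeta)}$ for a fixed $\eps_0>0$. The space is \emph{roughly starlike} if every point is at bounded distance from a geodesic ray starting at $O$.

\begin{theorem}[\cite{BHK,BB}]\label{t:GH}
Let $\Omega$ be bounded and $(\Omega,k)$ hyperbolic. There is $C$, depending only on $n$ and the hyperbolicity constant, such that every path $\beta$ in $\Omega$ from $X$ to $X'$ satisfies $\ell([X,X'])\le C\ell(\beta)$ and meets $B(Y,C\delta(Y))$ for every $Y\in[X,X']$.
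\end{theorem}

A bounded uniform domain is hyperbolic and roughly starlike. For such a domain the identity extends to a homeomorphism $\Omega\cup Z\to\overline\Omega$ that is quasisymmetric on $Z$ \cite[Chapter 3]{BHK}.

\begin{theorem}[\cite{BS}]\label{t:BS}
Consider two proper, geodesic, roughly starlike hyperbolic spaces whose boundaries at infinity are connected and have diameter $\approx1$. Every quasisymmetric homeomorphism between the boundaries is induced by a quasi-isometry, quantitatively.
\end{theorem}

Each ball $B_k(X,R)$ is covered by $C(n,R)$ balls of radius $1$. Therefore $Z$ is doubling \cite[Section 9]{BS}.

\subsection{Uniformization of metric spheres}
Let $(Z,d)$ be a compact metric space and let $r_m\to0$. Let $V_m$ be a maximal $r_m$-separated subset of $Z$, and put $U_v=B(v,2r_m)$ for $v\in V_m$. A \emph{chain} from $F_1$ to $F_2$ is a sequence of distinct points of $V_m$ such that consecutive sets $U_v$ intersect, the first meets $F_1$ and the last meets $F_2$. Put
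\[
\Mod_m(F_1,F_2)=\inf_\rho\sum_{v\in V_m}\rho(v)^2,\qquad
\Delta(F_1,F_2)=\frac{\dist(F_1,F_2)}{\min\{\diam F_1,\diam F_2\}},
\]
where $\rho\ge0$ must have sum at least $1$ along every chain from $F_1$ to $F_2$.

\begin{theorem}[{\cite[Theorem 11.1]{BK}}]\label{t:BK}
Let $Z$ be doubling, LLC and homeomorphic to $\Sp^2$. Suppose that there are $t_0$ and a function $\Psi$ decreasing to $0$ such that $\Mod_m(F_1,F_2)\le\Psi(\Delta(F_1,F_2))$ for all $m$ and all continua $F_1,F_2$ of diameter at least $r_m$ with $\Delta(F_1,F_2)\ge t_0$. Then $Z$ is quasisymmetric to $\Sp^2$, quantitatively.
\end{theorem}

This is the special case of the cited theorem for the covers $\{U_v\}$. They are $K$-approximations in the sense of \cite{BK} because $Z$ is doubling and LLC.

\subsection{Approximation by homeomorphisms}
A continuous map $F\colon M\to\Sp^{n+1}$ is an \emph{$\eps$-equivalence} if there are a continuous map $G$ and homotopies $FG\simeq\id$ and $GF\simeq\id$ such that the tracks of the first homotopy, and the $F$-images of the tracks of the second, have spherical diameter less than $\eps$.

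\begin{theorem}[\cite{CF} for $n\ge4$, \cite{Ja} for $n=2$]\label{t:alpha}
For each $\alpha>0$ there is $\eps>0$ such that, if $M$ is homeomorphic to $\Sp^{n+1}$, every $\eps$-equivalence $M\to\Sp^{n+1}$ is within distance $\alpha$ of a homeomorphism.
\end{theorem}

\begin{theorem}[{\cite[Theorem 5.1]{EK}}]\label{t:EK}
Let $U\subset\R^{n+1}$ be open, $S\subset U$ compact and $\eps>0$. There is $\eta>0$ such that each embedding $e\colon U\to\R^{n+1}$ moving points by at most $\eta$ agrees on $S$ with a homeomorphism $\hat e$ of $\R^{n+1}$ moving points by at most $\eps$. The map $e\mapsto\hat e$ is continuous for locally uniform convergence, and $\hat e=\id$ if $e$ is the inclusion.
\end{theorem}

In \cite{EK}, $e$ is deformed inside a compact subset of $U$ to an embedding $e'$ that is the identity on a fixed neighbourhood of $S$. The form above follows by taking $\hat e=(e')^{-1}e$, extended by the identity.

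\begin{theorem}[{\cite[Section 7]{TV1}}]\label{t:TV}
Let $n\ne3$ and let $H$ be a homeomorphism between proper subdomains of $\R^{n+1}$. If $H$ and $H^{-1}$ are uniformly continuous for the quasihyperbolic metrics, then $H$ is within distance $1$ of a homeomorphism that is bi-Lipschitz for these metrics. Its constant depends only on $n$ and the moduli of continuity.
\end{theorem}

\section{Connectivity implies contractibility and hyperbolicity}\label{s:hyp}

We begin with two standard facts of coarse topology.

\begin{lemma}\label{l:hur}
If $\Omega$ satisfies the Harnack disc condition and $(\Omega,k)$ is uniformly acyclic, then $(\Omega,k)$ is uniformly contractible.
\end{lemma}

\begin{proof}
All balls in this proof are concentric $k$-balls, and each enlargement depends only on the previous radius. We show by induction on $i$ that maps of $i$-dimensional complexes into a ball are null-homotopic in a larger ball. The case $i=1$ is the Harnack disc condition, and the case $i=n+1$ proves the lemma.

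Let $i\ge2$. A map of $\Sp^i$ into a ball is null-homologous in a larger ball $B'$. Triangulate $B'$ and attach the cone over its $(i-1)$-skeleton. The resulting space is $(i-1)$-connected, so our map is null-homotopic in it by the Hurewicz theorem. By induction, the inclusion of $B'$ into a larger ball $B''$ extends over the cone. Hence the map is null-homotopic in $B''$. Finally, by induction, a map of an arbitrary $i$-complex is homotopic in a larger ball to a map that factors through a wedge of $i$-spheres.
\end{proof}

A map has \emph{local oscillation at most $A$} if each point has a neighbourhood whose image has diameter at most $A$.

\begin{lemma}\label{l:cont}
Let $(\Omega,k)$ be uniformly contractible, $P$ a smooth manifold and $P_0$ a union of components of $\partial P$. Suppose that $u\colon P\to\Omega$ has local oscillation at most $A$ and that $u|_{P_0}$ is continuous. Then $u$ is within distance $A'$ of a continuous map that equals $u$ on $P_0$. Here $A'$ depends only on $A$, $\dim P$ and the contractibility constants.
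\end{lemma}

\begin{proof}
Triangulate $P$ so that the image of each simplex has diameter at most $A$. Keep $u$ on $P_0$ and on the vertices, and extend over one skeleton at a time by uniform contractibility.
\end{proof}

From here to the end of Section \ref{s:mod}, $\Omega$ is a bounded domain in $\R^3$.

\begin{lemma}\label{l:uc}
If $E$ is connected and $\Omega$ satisfies the Harnack disc condition, then $(\Omega,k)$ is uniformly contractible.
\end{lemma}

\begin{proof}
We check uniform acyclicity. The Harnack disc condition deals with $H_1$, and open subsets of $\R^3$ have no homology above degree $2$. Let $B=B_k(X,R)$, and let $\widetilde B$ be the complement of the component of $\Sp^3\setminus B$ containing $E\cup\{\infty\}$. By Alexander duality, $H_2(\widetilde B)=0$.

Let $Y\in\widetilde B$. Every ray from $Y$ meets $B$, so $Y$ is in the convex hull of $B$. The segment from $Y$ to a nearest point of $E$ also meets $B$, and $\delta$ decreases along it. Thus $Y$ is joined to $B$ by a segment of length at most $\diam B$ on which $\delta\ge\inf_B\delta$. This gives $\widetilde B\subset B_k(X,R')$ with $R'=R'(R)$. Now apply Lemma \ref{l:hur}.
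\end{proof}

The next lemma is a linear isoperimetric inequality in which multiplicities are ignored.

\begin{lemma}\label{l:hull}
Suppose that $\Omega$ is simply connected and $E$ is $\lambda$-LLC. Every rectifiable loop $\gamma$ in $\Omega$ of $k$-diameter at least $1$ is null-homologous in a union of at most $C\ell_k(\gamma)$ open sets of bounded $k$-diameter.
\end{lemma}

\begin{proof}
Let $X_0\in\gamma$, $s=\diam\gamma$ and
\[
S=\{X\in\Omega:\ |X-X_0|\le4\lambda s,\ \dist(X,\gamma)\le4\lambda\,\delta(X)\}.
\]
Let $W$ be the union of slight open dilates of the Whitney cubes of $\Omega$ that meet $S$.

We first count these cubes. The assumption on the diameter gives $\delta(X_0)\le4s$. So such a cube $Q$ has side length $\ell(Q)\lesssim s$, and $\dist(Q,\gamma)\lesssim\ell(Q)$. Hence $\gamma$ has length $\gtrsim\ell(Q)$ in a fixed dilate $CQ$. If $X\in CQ$, then $\ell(Q)\gtrsim\delta(X)$, and for a given $X$ there are boundedly many such cubes of each size. The number of cubes is therefore at most a constant times
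\[
\int_\gamma\ \sum_{Q:\,X\in CQ}\frac1{\ell(Q)}\,ds(X)\lesssim\ell_k(\gamma).
\]

Let $\vartheta\colon\Sp^3\setminus\gamma\to\R/\Z$ be a continuous map whose degree on each loop is the linking number of that loop with $\gamma$. By Alexander duality, $\gamma$ is null-homologous in an open set containing it if and only if $\vartheta$ has a continuous real lift on the complement of that set. Thus $\vartheta$ has a lift $\tilde\vartheta$ on $E\cup\{\infty\}$, and we need one on $\Sp^3\setminus W$.

For $z\in E$ let $B_z=B(z,\dist(z,\gamma)/(3\lambda))$, and let $B_\infty=\Sp^3\setminus\overline B(X_0,4\lambda s)$. These sets cover $\Sp^3\setminus S$. On each $B_z$, including $z=\infty$, take the lift that equals $\tilde\vartheta$ at $z$. We claim that these lifts agree on overlaps.

Suppose that $B_z$ meets $B_{z'}$, where $z,z'\in E$ and $r=\dist(z,\gamma)\ge\dist(z',\gamma)$. The ball $B(z,r)$ misses $\gamma$. It contains $B_z$, $B_{z'}$ and, by Definition \ref{d:llc}(i), a continuum in $E$ through $z$ and $z'$. The lift on $B(z,r)$ that equals $\tilde\vartheta$ at $z$ equals it on the whole continuum. So it restricts to both of our lifts.

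If $B_z$ meets $B_\infty$, then $|z-X_0|\ge2\lambda s$. The same argument applies to the simply connected set $\Sp^3\setminus\overline B(X_0,s)$, now with Definition \ref{d:llc}(ii). This proves the claim and the lemma.
\end{proof}

\begin{proposition}\label{p:hyp}
If $\Omega$ is simply connected and $E$ is $\lambda$-LLC, then $(\Omega,k)$ is Gromov hyperbolic, with a constant depending only on $\lambda$.
\end{proposition}

\begin{proof}
All distances in this proof are quasihyperbolic. Take a geodesic triangle, and let $t$ be the largest distance from a point of one side to the union of the other two. We assume $t\ge3$ and bound $t$. Suppose that the maximum is attained at $P\in[X_-,X_+]$, and let $X_0$ be the third vertex.

\textbf{Part 1:} \emph{a short detour around $P$.} Removing $B_k(P,t/2)$ from $[X_-,X_+]$ leaves two arcs $I_\pm\ni X_\pm$. Call these arcs and the other two sides \emph{pieces}. Two pieces are \emph{linked} if they have points within distance $9t$ of $P$ that are joined by a path of length at most $t$ outside $B_k(P,t/2)$. We claim that a sequence of links connects $I_-$ to $I_+$.

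Suppose not. Consider the point of $I_-$ at distance $2t$ from $P$, or $X_-$ if there is no such point. It links $I_-$ to a side $\alpha$ through $X_0$ that has a point $W$ with $k(W,P)\le3t$. In the same way $I_+$ is linked to a side through $X_0$, which must be the other one. So $\alpha$ is linked to no other piece than $I_-$.

Follow $\alpha$ from $W$ in both directions until reaching distance $8t$ from $P$ or an endpoint. This gives $W_1$, in the direction of $X_0$, and $W_2$. Each $W_i$ is a vertex or is at distance $8t$ from $P$, so it gives a link to another piece. Consequently neither is $X_0$ or $X_+$, and both are within $t$ of $I_-$. In particular $k(P,W_1)=8t$. With $r=k(P,W_2)$ we get
\[
5t+(r-3t)\le k(W_1,W)+k(W,W_2)=k(W_1,W_2)\le12t-r .
\]
Thus $r\le5t$, which forces $W_2=X_-$. But then $I_-$ lies within $5t$ of $P$ and cannot come within $t$ of $W_1$. This proves the claim.

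\textbf{Part 2:} \emph{comparison of areas.} By Part 1 there is a loop $\gamma$ of length at most $100t$ consisting of a geodesic of length $t$ centred at $P$ and a path $A_4$ outside $B_k(P,t/2)$. Divide the geodesic into consecutive thirds $A_1,A_2,A_3$. Then $k(A_1,A_3)\ge t/3$ and $k(A_2,A_4)\ge t/3$. Let $\Phi=(k(\cdot,A_1),k(\cdot,A_2))\colon\Omega\to\R^2$. The loop $\Phi\circ\gamma$ has winding number $\pm1$ around each point of $(0,t/3)^2$. So this square lies in the $\Phi$-image of any set in which $\gamma$ is null-homologous. Since $\Phi$ is Lipschitz, Lemma \ref{l:hull} gives $t^2\lesssim t$.
\end{proof}

\section{The boundary at infinity is a sphere}\label{s:sphere}

In this section and the next, $\Omega$ satisfies condition (c) of Theorem \ref{t:main}. By Lemma \ref{l:uc}, $(\Omega,k)$ is uniformly contractible, and in particular contractible.

Let $P$ be a smooth manifold without boundary, of dimension at most $2$. Let $u_0\colon P\to\Omega$ be continuous and let $u_1\colon P\to\Omega$ have bounded local oscillation. By hyperbolicity, moving at constant speed along $[u_0(p),u_1(p)]$ defines a map on $P\times[0,1]$ with bounded local oscillation. Lemma \ref{l:cont} turns it into a homotopy starting from $u_0$, which we call a \emph{geodesic homotopy}. For a constant $R_0\lesssim1$, the track of $p$ stays within $R_0$ of $[u_0(p),u_1(p)]$ and ends within $R_0$ of $u_1(p)$. If $u_1$ is continuous, we let the homotopy end at $u_1$.

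\begin{lemma}\label{l:star}
The space $(\Omega,k)$ is roughly starlike, and $\diam Z\approx1$.
\end{lemma}

\begin{proof}
Suppose that $X$ is at distance more than $R_0+1$ from all geodesic rays starting at a point $W$. By the Arzel\`a--Ascoli theorem, for a large smooth domain $G\Subset\Omega$ containing $X$, all geodesics from $\partial G$ to $W$ stay at distance more than $R_0$ from $X$. A geodesic homotopy then contracts $\partial G$ in $\Omega\setminus\{X\}$. This is impossible, since $\partial G$ has degree one around $X$.

Taking $W=O$ gives the first assertion. Taking $X=O$ and letting $W$ tend to infinity, we find a geodesic line within $R_0+1$ of $O$. This gives the second.
\end{proof}

\begin{lemma}\label{l:llc}
The space $Z$ is connected and LLC, and no set of at most two points separates it.
\end{lemma}

\begin{proof}
Let $K\subset Z$ be closed. Suppose that $Z\setminus K=U_1\cup U_2$ with disjoint open sets $U_1\ni a$ and $U_2\ni b$. In a metric on $\Omega\cup Z$, the function $\dist(\cdot,K\cup U_2)-\dist(\cdot,K\cup U_1)$ is positive on $U_1$ and negative on $U_2$. Approximate it in $\Omega$, with an error tending to $0$ at $Z$, by a smooth function having $0$ as a regular value. The zero set is a properly embedded surface $\Sigma\subset\Omega$ that accumulates in $Z$ only on $K$. Every long enough segment of a geodesic line $(a,b)$ has intersection number $1$ modulo $2$ with $\Sigma$.

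If $K=\emptyset$, then $\Sigma$ is compact and can be contracted in $\Omega$ to a point off $(a,b)$. This is a contradiction, so $Z$ is connected.

Suppose that $K$ has at least two points. The union $C(K)$ of the geodesic lines with both ends in $K$ is quasiconvex. A nearest point projection $\pi$ onto its closure has bounded local oscillation, and if $X\to\xi\in K$, then the whole geodesic $[X,\pi(X)]$ tends to $\xi$. So a geodesic homotopy from the inclusion of $\Sigma$ towards $\pi$ is proper and accumulates only on $K$. It therefore preserves the intersection number with long segments of $(a,b)$. We conclude that
\begin{equation}\label{e:sep}
(a,b)\text{ passes within bounded distance of a line }(p,q)\text{ with }p,q\in K.
\end{equation}

If $K=\{p,q\}$, a partition of unity lets us replace $\pi$ by a continuous map into one line $(p,q)$, at bounded distance from $\pi$. The homotopy then ends in this line. A locally rectifiable curve does not separate $\Omega$, so our segment is homotopic, with fixed endpoints, to a path that misses $(p,q)$. This is a contradiction. Hence no pair of points separates $Z$. As $Z$ is infinite, no single point does either.

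Suppose that the two lines in \eqref{e:sep} pass near a point $W$. Up to additive constants, $k(O,W)$ is at least $(a|b)$ and $(p|q)$, and at most the largest Gromov product of a point of $\{a,b\}$ with a point of $\{p,q\}$. Thus
\[
\dist(\{a,b\},\{p,q\})\lesssim\min\{d(a,b),d(p,q)\}.
\]
For a large constant $\lambda$, this is impossible if $a,b\in B(\xi,r)$ and $K=Z\setminus B(\xi,\lambda r)$. It is also impossible if $a,b\notin B(\xi,r)$ and $K=\overline B(\xi,r/\lambda)$. In both cases $a$ and $b$ lie in one quasicomponent of $Z\setminus K$, and hence in one component of its compact closure. So $Z$ is $2\lambda$-LLC.
\end{proof}

\begin{proposition}\label{p:sphere}
The space $Z$ is homeomorphic to $\Sp^2$.
\end{proposition}

\begin{proof}
By Bing's theorem \cite{Bi1}, a nondegenerate locally connected metric continuum is a sphere if every simple closed curve separates it and no pair of points does. By Lemma \ref{l:llc}, it remains to consider a simple closed curve $J\colon\Sp^1\to Z$.

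Let $\mathbb D$ be the open unit disc. Send $re^{i\theta}$ to the point at distance $-\log(1-r)$ on a ray from $O$ to $J(e^{i\theta})$. By Lemma \ref{l:cont}, this map is at bounded distance from a smooth map $c\colon\mathbb D\to\Omega$. The map $c$ is proper and has boundary values $J$.

For $X\in\Omega\setminus c(\mathbb D)$, let $\chi(X)$ be the intersection number modulo $2$ of $c$ with a path from a fixed point of this set to $X$. It is well defined because $\Omega$ is simply connected. Points close to a given $\xi\in Z\setminus J$ are joined by geodesics missing $c(\mathbb D)$. So $\chi$ extends to a locally constant function on $Z\setminus J$.

By Tietze's theorem, $J^{-1}$ extends to a continuous map $\psi\colon\Omega\cup Z\to\overline{\mathbb D}$. We may arrange that $|\psi|<1$ off $J$ and that $\psi$ is smooth in $\Omega$. The map $\psi\circ c$ has degree one. If $y\in\mathbb D$ is a regular value of $\psi|_\Omega$ and of $\psi\circ c$, then $c$ meets the $1$-manifold $\Omega\cap\psi^{-1}(y)$ transversally, an odd number of times. Some component is met an odd number of times. It cannot be a circle, so it is a properly embedded line. Its two ends accumulate at points of $Z\setminus J$ with different values of $\chi$. Hence $J$ separates $Z$.
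\end{proof}

\section{The area bound implies a modulus estimate}\label{s:mod}

We now also assume \eqref{e:area}. For $\xi\in Z$ fix a unit speed geodesic ray $\gamma_\xi$ from $O$ to $\xi$, and put
\[
b_\xi(X)=\lim_{t\to\infty}(X|\gamma_\xi(t)).
\]
This function is $1$-Lipschitz for $k$. It measures where $[O,X]$ branches off $\gamma_\xi$.

\begin{lemma}\label{l:cross}
There are constants $A_0,C_0\ge1$ with the following property. Let $j\ge0$ and $Y=\gamma_\xi(j)$. Every path $\beta$ in $\Omega$ joining $\{b_\xi\le j-A_0\}$ to $\{b_\xi\ge j+A_0\}$ has Euclidean length at least $\delta(Y)/C_0$ inside $B(Y,C_0\delta(Y))$.
\end{lemma}

\begin{proof}
For large $A_0$, the geodesic between the endpoints of $\beta$ passes within bounded $k$-distance of $Y$. Its $k$-length is at least $2$, so its Euclidean length is $\gtrsim\delta(Y)$. By Theorem \ref{t:GH}, $\ell(\beta)\gtrsim\delta(Y)$ and $\beta$ meets a ball $B(Y,C\delta(Y))$. Either $\beta$ stays in the double of this ball or it crosses the annulus between the two. The conclusion holds in both cases.
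\end{proof}

Let $r_m=e^{-\eps_0m}$ for $m\ge1$, and let $V_m$ be as in Theorem \ref{t:BK}. For $v\in V_m$ put $X_v=\gamma_v(m)$. We want to assign to each $X_v$ a part of $\pom$ of area $\gtrsim\delta(X_v)^2$, with bounded overlap. We do this by counting intersections with lines.

\begin{lemma}\label{l:grid}
There is a constant $\theta\in(0,1/10)$ such that, for each $X\in\Omega$, the edges of every cubical grid of mesh $\theta\delta(X)$ meet $E\cap B(X,3\delta(X))$.
\end{lemma}

\begin{proof}
Normalize $\delta(X)=1$ and take $z\in E$ with $|z-X|=1$. Choose a cube $Q$, made of grid cubes, with $B(z,1/2)\subset Q\subset B(z,2)$. Suppose that all grid edges in $\partial Q$ lie in $\Omega$.

If a grid square $F\subset\partial Q$ meets $E$, then $\delta\le2\theta$ on $\partial F$. Contract $\partial F$ to one of its vertices by a geodesic homotopy. By Theorem \ref{t:GH} the geodesics involved have Euclidean length $\lesssim\theta$, so the resulting disc has diameter $\lesssim\theta$. Replacing each such $F$ by this disc gives a map $\partial Q\to\Omega$ that moves points by $\lesssim\theta$. For small $\theta$ it has degree one around $z$. This is impossible because $\Omega$ is contractible.
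\end{proof}

\begin{lemma}\label{l:pack}
For all $m\ge1$, $Y\in\Omega$ and $\kappa\ge1$,
\[
\sum_{v\in V_m:\ |X_v-Y|\le\kappa\delta(Y)}\delta(X_v)^2\le C(\kappa)\,\delta(Y)^2 .
\]
\end{lemma}

\begin{proof}
Distinct $v,v'\in V_m$ satisfy $(v|v')\le m+C$. So for a large constant $A_1$ the open sets
\[
H_v=\{X\in\Omega:\ b_v(X)>m+A_1\}
\]
are pairwise disjoint. Let $L$ be a large integer, fixed below. Put $X_v'=\gamma_v(m+A_1+2A_0L)$ and $\delta_v=\delta(X_v')$.

\textbf{Part 1:} \emph{short paths leave $H_v$ only through a small ball.} For $1\le i\le L$ let $Y_i=\gamma_v(m+A_1+(2i-1)A_0)$. A path in $\Omega$ that starts at $X'_v$ and leaves $H_v$ contains $L$ non-overlapping subpaths to which Lemma \ref{l:cross} applies, one for each $Y_i$. So it meets all the balls $B(Y_i,C_0\delta(Y_i))$, and its length is at least $\sum_i\delta(Y_i)/C_0$.

If there is such a path of length at most $6\delta_v$, let $B_v$ be the smallest of these balls. Its radius is at most $6C_0^2\delta_v/L$. Otherwise let $B_v=\emptyset$. In both cases, a path in $\Omega$ from $X'_v$ that has length at most $6\delta_v$ and misses $B_v$ stays in $H_v$.

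Fix $L\lesssim1$ so large that the radius of $B_v$ is at most $\theta\delta_v/5$. Then $\delta_v\approx\delta(X_v)$. Also, $B_v$ misses $B(X'_v,\delta_v/2)$, since its closure meets $\pom$ if it is nonempty.

\textbf{Part 2:} \emph{many lines reach $\pom$ from $H_v$.} We measure sets of lines parallel to the coordinate axes by the sum of the three planar Lebesgue measures. Let $\mathcal L_v$ be the set of such lines $l$ for which some point of $\pom\cap\overline B(X'_v,6\delta_v)$ is an endpoint of an open interval in $l\cap H_v$. This set is analytic, hence measurable.

Translate the standard grid of mesh $\theta\delta_v$ uniformly at random. Its edges meet $B_v$ with probability at most $3\pi/25<1/2$. Suppose that they do not. Go straight from $X'_v$ to a nearest vertex, and then along edges to a point given by Lemma \ref{l:grid}. This can be done with total length at most $6\delta_v$. By Part 1, the path stays in $H_v$ until it first meets $E$. So one of the grid lines belongs to $\mathcal L_v$. The expected number of grid lines in $\mathcal L_v$ is $|\mathcal L_v|/(\theta\delta_v)^2$, and therefore
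\[
|\mathcal L_v|\ge\tfrac12\theta^2\delta_v^2\gtrsim\delta(X_v)^2 .
\]

\textbf{Part 3:} \emph{summation.} For the $v$ in the sum, all the balls $\overline B(X_v',6\delta_v)$ lie in one ball $B$ of radius $\lesssim\kappa\delta(Y)$. The sets $H_v$ are disjoint, so a point of a line $l$ is an endpoint of an interval in $l\cap H_v$ for at most two $v$. By the multiplicity inequality for Lipschitz maps \cite[2.10.11]{Fe}, applied to the coordinate projections,
\[
\sum_v|\mathcal L_v|\le2\int\#(l\cap\pom\cap B)\,dl\le6\,\Hc^2(\pom\cap B).
\]
The lemma now follows from \eqref{e:area}.
\end{proof}

\begin{proposition}\label{p:qs}
The space $Z$ is quasisymmetric to $\Sp^2$, quantitatively.
\end{proposition}

\begin{proof}
We know that $Z$ is a doubling LLC sphere, so it suffices to prove the estimate in Theorem \ref{t:BK}. Let $F_1,F_2$ be continua with $r_m\le\diam F_1\le\diam F_2$ and with $\Delta=\Delta(F_1,F_2)$ large. Write $\dist(F_1,F_2)=e^{-\eps_0j_0}$ and $\diam F_1=e^{-\eps_0j_1}$. Then $-C\le j_0<j_1\le m$ and $j_1-j_0\approx\log\Delta$.

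Fix $\xi\in F_1$. Up to an additive constant, $b_\xi(X_v)=\min\{m,(v|\xi)\}$. Hence $b_\xi(X_v)\ge j_1-C$ if $U_v$ meets $F_1$, and $b_\xi(X_v)\le j_0+C$ if $U_v$ meets $F_2$.

Let $A_2$ and $\kappa$ be large constants. Choose an $A_2$-separated set $\mathcal J\subset[j_0+A_2,j_1-A_2]$ with $\#\mathcal J\approx\log\Delta$. For $j\in\mathcal J$ let $Y_j=\gamma_\xi(j)$, and put
\[
\rho_j(v)=\frac{\delta(X_v)}{\delta(Y_j)}\qquad\text{if }\ |b_\xi(X_v)-j|<\frac{A_2}2\ \text{ and }\ |X_v-Y_j|\le\kappa\delta(Y_j).
\]
Put $\rho_j(v)=0$ otherwise. These functions have disjoint supports, and $\sum_v\rho_j(v)^2\lesssim1$ by Lemma \ref{l:pack}.

Consider a chain from $F_1$ to $F_2$. Consecutive points $v,v'$ satisfy $k(X_v,X_{v'})\lesssim1$, so $[X_v,X_{v'}]$ has Euclidean length $\lesssim\delta(X_v)$. Together these geodesics form a path. It has a subpath $\beta$ in $\{|b_\xi-j|\le A_0\}$ that joins the two levels $j\pm A_0$. If $[X_v,X_{v'}]$ meets $\beta\cap B(Y_j,C_0\delta(Y_j))$, then $v$ is in the support of $\rho_j$, provided that $A_2$ and $\kappa$ are large enough. By Lemma \ref{l:cross}, the sum of $\rho_j$ along the chain is therefore at least a constant $c>0$. So $\rho=(c\,\#\mathcal J)^{-1}\sum_j\rho_j$ is admissible, and
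\[
\Mod_m(F_1,F_2)\lesssim\frac1{\#\mathcal J}\approx\frac1{\log\Delta}.\qedhere
\]
\end{proof}

\section{From quasi-isometries to bi-Lipschitz maps}\label{s:rigid}

This section proves Theorem \ref{t:rigid}. The results of controlled topology require small errors, whereas a quasi-isometry has bounded errors. We make the errors small by rescaling horizontal slabs of $\Hy^{n+1}=\{(x,y):x\in\R^n,\ y>0\}$.

\begin{proof}[Proof of Theorem \ref{t:rigid}]
\textbf{Part 1:} \emph{homotopies and charts.} By Lemma \ref{l:cont} we may assume that $g$ is continuous, that it has a continuous coarse inverse $f\colon\Omega\to\Hy^{n+1}$, and that there are homotopies $fg\simeq\id$ and $gf\simeq\id$ with bounded tracks. Fix $R\ge1$ that bounds the diameters of the tracks of the first homotopy, of the $f$-images of the tracks of the second, and of the $f$-images of sets of $k$-diameter at most $1$.

All these maps and homotopies are proper. Thus $\Omega$ is contractible and simply connected at infinity. An open subset of $\R^{n+1}$ with these properties is homeomorphic to $\R^{n+1}$, by \cite{Ed} for $n=2$ and by \cite{St} for $n\ge4$. So the one-point compactification $\Omega^*$ is a sphere.

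For $i\in\Z$ and large $T,K$, define the \emph{chart}
\[
\phi=\phi_{i,K}\colon\Hy^{n+1}\to\R^{n+1},\qquad\phi(x,y)=\Big(\frac{x}{Ke^{iT}},\ \frac{\log y}{T}-i\Big),
\]
and write $F=\phi\circ f$ and $G=g\circ\phi^{-1}$. On the range of a chart we use the maximum norm, and $S^r$ denotes the closed $r$-neighbourhood of $S$. Let $m=2^{n+5}$ and $\Pi=\R^n\times[-3m,3m]$. A \emph{cube} is a closed unit lattice cube in $\R^n\times[-2m,2m]$.

Given $\eta>0$, the following holds if $T\ge T(\eta)$ and $K\ge K(T,\eta)$:
\begin{equation}\label{e:small}
\diam\phi(S)\le\eta/2\quad\text{if }\phi(S)\cap\Pi\ne\emptyset\text{ and $S$ has hyperbolic diameter at most }4R.
\end{equation}
For fixed $T$ and $K$, the chart is locally bi-Lipschitz over $\Pi$, uniformly in $i$.

An embedding $h$ of a subset of $\Pi$ into $\Omega$ is \emph{$\eta$-controlled} if $|F(h(p))-p|\le\eta$ for all $p$. A family of embeddings into $(\Omega,k)$ is \emph{uniform} if its members and their inverses are uniformly equicontinuous.

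\medskip
\textbf{Part 2:} \emph{local embeddings.} We claim that, given $\eta\in(0,1)$, for large $T$ and then large $K$ there is a uniform family of $\eta$-controlled embeddings $h_Q\colon Q^1\to\Omega$, one for each $i$ and each cube $Q$.

Dilations and horizontal translations are isometries of $\Hy^{n+1}$. So we may assume that $i=0$ and that $Q$ meets the vertical axis, which leaves finitely many $Q$.

Given $\eps>0$, for large $T$ and then large $K$, the chart maps \emph{every} set of hyperbolic diameter at most $R$ to a set of spherical diameter less than $\eps$. Indeed, where $T^{-1}\log y\ge C/\eps$ the image is close to $\infty$, and elsewhere it has small Euclidean diameter. So $F$ extends to an $\eps$-equivalence $\Omega^*\to\Sp^{n+1}$. By Theorem \ref{t:alpha}, it is as close to a homeomorphism as we wish. The inverse of this homeomorphism restricts to an $\eta/2$-controlled embedding of $Q^1$ into $\Omega$.

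To obtain uniformity, we show that finitely many embeddings suffice. Normalize $\Omega$ by a similarity so that $g(0,1)=0$ and $\delta(0)=1$. The image of our embedding lies in $B_k(0,R_1)$, where $R_1$ depends only on $T$, $K$ and the data. Fix a cubical lattice whose cells have diameter less than $\tau=e^{-R_1-1}/4$, and a maximal $1$-separated set $\mathcal N\subset\Hy^{n+1}$. The \emph{type} of a normalized triple $(\Omega,f,Q)$ consists of $Q$, the set of lattice points $W\in B_k(0,R_1+1)$, and a point of $\mathcal N$ nearest to $f(W)$ for each such $W$. Among all triples with the given data there are only finitely many types.

Choose one triple of each type, together with its embedding $h$. The image of $h$ is covered by the balls $B(W,\tau)$. For any other triple $(\Omega',f',Q)$ of that type, $B(W,4\tau)\subset\Omega\cap\Omega'$, and the hyperbolic distance between $f$ and $f'$ is at most $2R+2$ on $B(W,\tau)$. By \eqref{e:small}, $h$ is an $\eta$-controlled embedding for that triple too. On the balls $B(W,\tau)$ the quasihyperbolic densities are bounded above and below. This proves the claim.

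\medskip
\textbf{Part 3:} \emph{gluing in one chart.} We claim that for each $\eps>0$ there is $\eta\in(0,\eps)$, depending only on $n$ and $\eps$, with the following property. Suppose that \eqref{e:small} holds and that we have a uniform family of $\eta$-controlled embeddings $h_Q\colon Q^1\to\Omega$, indexed by some collection of cubes. Then the union of these cubes has an $\eps$-controlled embedding $h$ such that
\begin{enumerate}
\item[(i)] the moduli of continuity of $h$ and $h^{-1}$ depend only on $n$, $\eps$ and the given moduli;
\item[(ii)] if the maps $h_{Q'}$ with $\dist(Q',Q)\le2^{n+2}$ are restrictions of one map, then $h$ equals this map on $Q$.
\end{enumerate}

First, if $\eta<1/10$, then
\begin{equation}\label{e:onto}
F^{-1}(Q^{3/4})\subset h_Q(Q^1).
\end{equation}
To see this, let $F(X)\in Q^{3/4}$, and let $X'$ be the image under $h_Q$ of the centre of $Q$. Go from $X$ to $GF(X)$ along a track of the homotopy, then to $GF(X')$ along the $G$-image of a segment, and then to $X'$ along a track. The $F$-image of this path lies in $Q^{3/4+\eta}$, so the path misses $h_Q(\partial Q^1)$. By invariance of domain it lies in $h_Q(Q^1)$.

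Colour the cubes with $2^{n+1}$ colours according to the parities of their coordinates. Distinct cubes of one colour are at distance at least $1$. Let $A_c$ be the union of the cubes in the collection with colours $1,\dots,c$, and let $s_c=2^{-c-1}$. We construct $\eta_c$-controlled embeddings $h_c$ of $A_c^{s_c}$, where $\eta_c\to0$ as $\eta\to0$. For the first colour, put $h_1=h_Q$ on $Q^{s_1}$.

Given $h_c$ and a cube $Q$ of colour $c+1$, let
\[
U=\operatorname{int}(A_c^{s_c}\cap Q^{1/2}),\qquad S=A_c^{s_{c+1}}\cap Q^{s_c}.
\]
Up to translation there are finitely many such pairs. By \eqref{e:onto}, the embedding $e=h_Q^{-1}h_c$ is defined on $U$, and it moves points by at most $\eta+\eta_c$. Let $\hat e$ be given by Theorem \ref{t:EK}, with $\hat e=\id$ if $U$ is empty. Define
\[
h_{c+1}=h_c\ \text{ on }A_c^{s_{c+1}},\qquad h_{c+1}=h_Q\circ\hat e\ \text{ on }Q^{s_{c+1}}.
\]
Since $\hat e=e$ on $S$, these formulas are compatible, and the second one holds on all of $A_{c+1}^{s_{c+1}}\cap Q^{s_c}$. The new map is $\eta_{c+1}$-controlled, with $\eta_{c+1}\to0$ as $\eta\to0$.

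Any two points at distance less than $s_{c+1}$ are covered by a single formula. If the images of two points are at $k$-distance at most $1$, then the points are within $2\eta_{c+1}+\eta$ of each other, which is less than $s_{c+1}$ for small $\eta$. So $h_{c+1}$ is an embedding.

By the Arzel\`a--Ascoli theorem, the maps $e$ lie in a compact family of embeddings determined by the previous moduli. As $e\mapsto\hat e$ is continuous, the maps $\hat e$ and their inverses are equicontinuous. This gives (i) for $h_{c+1}$. Finally, $\hat e=\id$ whenever $h_c=h_Q$ on $U$, and each step involves only adjacent cubes. This gives (ii) after the last colour, and the claim is proved.

\medskip
\textbf{Part 4:} \emph{gluing the slabs.} Let $\eta'$ be given by Part 3 for $\eps=1/10$, and let $\eta''$ be given by Part 3 for $\eps=\eta'$. Fix $T$ and $K$ so that Part 2 and \eqref{e:small} hold with $\eta=\eta''$. Apply Part 3 to all cubes in the chart $\phi_{i,K}$, for each $i\in m\Z$, and compose with the chart. We obtain a uniform family of embeddings
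\[
H_i\colon\{(x,y):|T^{-1}\log y-i|\le2m\}\to\Omega .
\]

Now use the chart $\phi=\phi_{i,K'}$ with $K'=Ke^{mT}$, which also satisfies \eqref{e:small}. It differs from $\phi_{i,K}$ by a horizontal contraction and from $\phi_{i+m,K}$ by a translation. So both $H_i\circ\phi^{-1}$ and $H_{i+m}\circ\phi^{-1}$ are $\eta'$-controlled on $\R^n\times[-1,m+1]$. Apply Part 3 to the cubes in $\R^n\times[0,m]$, using the first map for the lower half and the second for the upper half. By (ii), the result equals the first map on the bottom layer of cubes and the second on the top layer.

As $i$ varies, these embeddings therefore combine to a local homeomorphism $H\colon\Hy^{n+1}\to\Omega$, which equals $H_i$ where $|T^{-1}\log y-i|\le1$. The control shows that $fH$ is at bounded hyperbolic distance from the identity. So $H$ is at bounded distance from $g$, and in particular it is proper. It is thus a covering map, and it is a homeomorphism because $\Omega$ is simply connected.

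Two points whose values of $T^{-1}\log y$ differ by less than $1$ lie in a slab on which $H$ is a single one of our embeddings. By the control, this is the case whenever their images are at $k$-distance at most $1$. So (i) shows that $H$ and $H^{-1}$ are uniformly continuous, with moduli depending only on the data. Theorem \ref{t:TV} now gives the required map.
\end{proof}

\section{The Riemann mapping and Schoenflies theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:main}]
Assume (a). The ball satisfies the Harnack disc condition, which is quasiconformally invariant. The complement of $\Omega$ is LLC, with a constant depending only on the dilatation, by the theorem of Gehring and V\"ais\"al\"a \cite{GV}. So (b) holds.

Condition (b) implies (c) by Proposition \ref{p:hyp}, because an LLC set is connected.

Assume (c). By Proposition \ref{p:qs}, Lemma \ref{l:star} and Theorem \ref{t:BS}, there is a quasi-isometry $\Hy^3\to(\Omega,k)$. Lemma \ref{l:uc} and Theorem \ref{t:rigid} give a quasiconformal homeomorphism from the half-space onto $\Omega$. Composing with a M\"obius transformation gives (a). Each step is quantitative.
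\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sch}]
Both components of $\R^{n+1}\setminus\Sp^n$ satisfy the Harnack disc condition, since $n\ge2$. So the condition is necessary. For the converse, let $\Omega$ be the bounded component of $\R^{n+1}\setminus\varphi(\Sp^n)$.

We claim that $(\Omega,k)$ is uniformly acyclic. If not, there are $R$ and points $X_j$ such that $B_k(X_j,R)\to B_k(X_j,j)$ is nonzero on reduced homology. Apply similarities to obtain domains $\Omega_j$ with $X_j=0$ and $\delta(0)=1$. Each $\partial\Omega_j$ has three points in $B(0,3)$ with mutual distances $\approx1$. After precomposition with M\"obius transformations, the parametrizations of $\partial\Omega_j$ send a fixed triple to these points, and they are uniformly quasim\"obius. So a subsequence converges uniformly to an embedding $\Sp^n\to\Sp^{n+1}$ \cite{V1}.

Let $\Omega_\infty$ be the complementary component of the limit sphere that contains $0$. It is acyclic by Alexander duality. Each compact connected subset of $\Omega_\infty$ containing $0$ lies in $\Omega_j$ for large $j$, so $\infty\notin\Omega_\infty$.

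Cover the balls $B_k(X_j,R)$ by the cubes of a fixed fine lattice that meet them. Along a subsequence, the union of these cubes is one connected polyhedron $P$, and $\dist(P,\partial\Omega_j)$ is bounded below. Thus $P\subset\Omega_\infty$. The reduced homology of $P$ is finitely generated, so it vanishes in a compact connected set $P'$ with $P\subset P'\subset\Omega_\infty$. For large $j$, the set $P'$ has bounded $k$-diameter in $\Omega_j$. This contradiction proves the claim.

By Lemma \ref{l:hur}, $(\Omega,k)$ is uniformly contractible. The complementary components of a quasisymmetrically embedded $\Sp^n$ are uniform domains \cite{V2}, so $\pom$ is quasisymmetrically identified with the boundary at infinity. By Theorems \ref{t:BS} and \ref{t:rigid}, $\varphi$ extends to a homeomorphism from the closed ball onto $\overline\Omega$ that is quasiconformal in the interior.

An inversion centred at a point $X_0\in\Omega$ maps the other component onto $\Omega'\setminus\{X_0\}$, where $\Omega'$ is a bounded domain whose boundary is a quasisymmetric sphere. The punctured domain satisfies the Harnack disc condition. So does $\Omega'$: a loop can first be pushed off $B(X_0,\frac12\dist(X_0,\partial\Omega'))$, and outside this ball the two distances to the boundary are comparable. Hence the preceding argument also extends $\varphi$ to the outside of the ball.

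The two extensions form a homeomorphism of $\Sp^{n+1}$. It is quasiconformal because a round sphere is removable. We make it fix $\infty$ by precomposing with a diffeomorphism supported outside the closed unit ball.

Finally, for $n\ne3$, a bi-Lipschitz map of a closed subset of $\R^{n+1}$ that has a quasiconformal extension to $\R^{n+1}$ also has a bi-Lipschitz one \cite{TV3}. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cad}]
A bounded chord-arc domain satisfies \eqref{e:area}, and it is uniform and hence hyperbolic. So the equivalence in (a) follows from Theorem \ref{t:main}(c). A quasiconformal map between bounded uniform domains extends to a quasisymmetric map of the closures \cite{V1}. Thus $\pom$ is an ADR quasisymmetric sphere. In particular it is linearly locally contractible, and it supports a weak $1$-Poincar\'e inequality by Semmes' theorem \cite{Se1}. Part (b) follows from (a) and Theorem \ref{t:sch}.
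\end{proof}

\section{Counterexamples and questions}\label{s:ex}

The following examples show the role of each assumption in the implication from (b) to (a) in Theorem \ref{t:main}.

\begin{example}\label{e:wild}
A Fox--Artin ball in $\R^3$, whose complement is not simply connected, can be realized as a bi-Lipschitz image of the closed unit ball; see \cite{Ge,LV}. Its boundary is ADR and supports a weak $1$-Poincar\'e inequality. After an inversion, its exterior becomes a bounded domain with LLC complement that is not even homeomorphic to a ball. So no bi-Lipschitz invariant property of the boundary can replace the Harnack disc condition. The example also shows that the conditions on the two sides in Theorem \ref{t:sch} are independent.
\end{example}

\begin{example}
In a convex domain $\delta$ is concave, so a loop can be contracted in its convex hull without approaching the boundary. Thus the boxes $(0,1)^2\times(0,\eps)$ satisfy the Harnack disc condition and \eqref{e:area} uniformly in $\eps\in(0,1)$. The LLC constants of their complements tend to infinity as $\eps\to0$. By \cite{GV}, so do the dilatations of any maps from the ball onto them.
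\end{example}

\begin{example}\label{e:snow}
Let $G\subset\R^2$ be the von Koch snowflake domain. It is a conformal image of the disc and has LLC complement. It follows that $G\times\R$ satisfies the Harnack disc condition and has LLC complement. Since $\partial G$ has no rectifiable subarc, $G\times\R$ is not a quasiconformal image of the ball \cite{V3}. An inversion gives a bounded domain with the same three properties. So \eqref{e:area} cannot be omitted.
\end{example}

The proof of Theorem \ref{t:rigid} ends with Theorem \ref{t:TV}, which is not available in $\R^4$.

\begin{problem}
Does Theorem \ref{t:sch} hold for embeddings of $\Sp^3$ into $\R^4$?
\end{problem}

Theorem \ref{t:BK} is special to dimension two. Semmes \cite{Se2} constructed Ahlfors regular, linearly locally contractible $3$-spheres that are not quasisymmetric to $\Sp^3$. This suggests that Theorem \ref{t:main} is special to $\R^3$.

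\begin{problem}
Let $n\ge3$. Is there a bounded $2$-sided chord-arc domain in $\R^{n+1}$, with uniformly contractible quasihyperbolic metric, that is not a quasiconformal image of the ball?
\end{problem}

\begin{thebibliography}{AHMNT}

\bibitem[Ah]{Ah} L. V. Ahlfors, \emph{Quasiconformal reflections}, Acta Math. 109 (1963).

\bibitem[Al]{Al} P. Alestalo, \emph{Uniform domains of higher order}, Ann. Acad. Sci. Fenn. Ser. A I Math. Diss. 94 (1994).

\bibitem[At]{At} O. Attie, \emph{Quasi-isometry classification of some manifolds of bounded geometry}, Math. Z. 216 (1994).

\bibitem[AHMNT]{AHMNT} J. Azzam, S. Hofmann, J. M. Martell, K. Nystr\"om and T. Toro, \emph{A new characterization of chord-arc domains}, J. Eur. Math. Soc. 19 (2017).

\bibitem[BB]{BB} Z. M. Balogh and S. M. Buckley, \emph{Geometric characterizations of Gromov hyperbolicity}, Invent. Math. 153 (2003).

\bibitem[BM]{BM} M. Bestvina and G. Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).

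\bibitem[Bi1]{Bi1} R. H. Bing, \emph{The Kline sphere characterization problem}, Bull. Amer. Math. Soc. 52 (1946).

\bibitem[Bi2]{Bi2} R. H. Bing, \emph{A surface is tame if its complement is $1$-ULC}, Trans. Amer. Math. Soc. 101 (1961).

\bibitem[BHK]{BHK} M. Bonk, J. Heinonen and P. Koskela, \emph{Uniformizing Gromov hyperbolic spaces}, Ast\'erisque 270 (2001).

\bibitem[BK]{BK} M. Bonk and B. Kleiner, \emph{Quasisymmetric parametrizations of two-dimensional metric spheres}, Invent. Math. 150 (2002).

\bibitem[BS]{BS} M. Bonk and O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000).

\bibitem[BH]{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Can]{Can} J. W. Cannon, \emph{The combinatorial Riemann mapping theorem}, Acta Math. 173 (1994).

\bibitem[Car]{Car} L. Carleson, \emph{The extension problem for quasiconformal mappings}, in Contributions to analysis, Academic Press, 1974.

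\bibitem[CF]{CF} T. A. Chapman and S. Ferry, \emph{Approximating homotopy equivalences by homeomorphisms}, Amer. J. Math. 101 (1979).

\bibitem[Ed]{Ed} C. H. Edwards, Jr., \emph{Open $3$-manifolds which are simply connected at infinity}, Proc. Amer. Math. Soc. 14 (1963).

\bibitem[EK]{EK} R. D. Edwards and R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).

\bibitem[Fe]{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[Ge]{Ge} F. W. Gehring, \emph{Extension theorems for quasiconformal mappings in $n$-space}, J. Analyse Math. 19 (1967).

\bibitem[GO]{GO} F. W. Gehring and B. G. Osgood, \emph{Uniform domains and the quasi-hyperbolic metric}, J. Analyse Math. 36 (1979).

\bibitem[GV]{GV} F. W. Gehring and J. V\"ais\"al\"a, \emph{The coefficients of quasiconformality of domains in space}, Acta Math. 114 (1965).

\bibitem[Gr]{Gr} M. Gromov, \emph{Hyperbolic groups}, in Essays in group theory, Springer, 1987.

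\bibitem[HY]{HY} J. Heinonen and S. Yang, \emph{Strongly uniform domains and periodic quasiconformal maps}, Ann. Acad. Sci. Fenn. Ser. A I Math. 20 (1995).

\bibitem[Ja]{Ja} W. Jakobsche, \emph{Approximating homotopy equivalences of $3$-manifolds by homeomorphisms}, Fund. Math. 130 (1988).

\bibitem[LV]{LV} J. Luukkainen and J. V\"ais\"al\"a, \emph{Elements of Lipschitz topology}, Ann. Acad. Sci. Fenn. Ser. A I Math. 3 (1977).

\bibitem[Ol]{Ol} A. Yu. Ol'shanskii, \emph{Hyperbolicity of groups with subquadratic isoperimetric inequality}, Internat. J. Algebra Comput. 1 (1991).

\bibitem[Se1]{Se1} S. Semmes, \emph{Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities}, Selecta Math. 2 (1996).

\bibitem[Se2]{Se2} S. Semmes, \emph{Good metric spaces without good parameterizations}, Rev. Mat. Iberoamericana 12 (1996).

\bibitem[St]{St} J. Stallings, \emph{The piecewise-linear structure of Euclidean space}, Proc. Cambridge Philos. Soc. 58 (1962).

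\bibitem[TT]{TT} O. Tapiola and X. Tolsa, \emph{Connectivity conditions and boundary Poincar\'e inequalities}, arXiv:2205.11667.

\bibitem[TV1]{TV1} P. Tukia and J. V\"ais\"al\"a, \emph{Lipschitz approximation and quasiconformal extension}, Ann. Acad. Sci. Fenn. Ser. A I Math. 6 (1981).

\bibitem[TV2]{TV2} P. Tukia and J. V\"ais\"al\"a, \emph{Quasiconformal extension from dimension $n$ to $n+1$}, Ann. of Math. 115 (1982).

\bibitem[TV3]{TV3} P. Tukia and J. V\"ais\"al\"a, \emph{Bilipschitz extensions of maps having quasiconformal extensions}, Math. Ann. 269 (1984).

\bibitem[V1]{V1} J. V\"ais\"al\"a, \emph{Quasim\"obius maps}, J. Analyse Math. 44 (1984/85).

\bibitem[V2]{V2} J. V\"ais\"al\"a, \emph{Invariants for quasisymmetric, quasim\"obius and bilipschitz maps}, J. Analyse Math. 50 (1988).

\bibitem[V3]{V3} J. V\"ais\"al\"a, \emph{Quasiconformal maps of cylindrical domains}, Acta Math. 162 (1989).

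\end{thebibliography}

\end{document}
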